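\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\begin{document}

\title{\textbf{Rotating partitions: envy-freeness up to a constant number of items for any number of agents}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the division of indivisible items among $n$ agents whose valuations are arbitrary set functions. We prove that all the items can be allocated, in bundles whose sizes differ by at most one, so that the envy of any agent disappears after removing a constant number of items from each bundle. The constant depends neither on the instance nor on $n$. Earlier guarantees of this kind required $n$ to be a prime power, even for monotone valuations. Next, for marginal values in $[-1,1]$, we show that transfers of total size $O(n)$ eliminate envy altogether. Finally, we obtain a total subsidy of $O(n)$ for nonpositive valuations, and also whenever all minimax shares are at least $400n$. The bounds for transfers and for nonpositive valuations are tight up to a constant factor. \medskip

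\noindent \textit{JEL classification:} D63, C78

\noindent \textit{2020 AMS Subject classification:} 91B32, 55M20

\noindent \textit{Key words:} Envy-freeness, Balanced allocations, Non-additive valuations, Transfers, Subsidies.
\end{abstract}

\section{Introduction}

Organizations often have to distribute tasks, shifts or equipment among members with equal rights. Two requirements arise at once: everybody should get about the same number of items, and nobody should prefer the share of somebody else. Since the items cannot be split, the second requirement has to be relaxed. One may disregard a few items when comparing shares, or one may compensate the agents with money.

Our model puts no structure on preferences. Items may be complements or substitutes, and an item that improves one bundle may spoil another. We ask how many items must be disregarded, or how much money must be paid, in the worst case.

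Envy-freeness up to one item goes back to Lipton et al.\ (2004) and Budish (2011). For restrictions on the sizes of the bundles see Biswas and Barman (2018), Kyropoulou et al.\ (2020) and the survey by Suksompong (2021). For non-monotone valuations see B\'erczi et al.\ (2024). The work closest to ours is the preprint \emph{Balanced Fair Division} (2026). When $n$ is a prime power, it obtains balanced allocations that are envy-free up to one item from each of the two bundles compared. It leaves open the other values of $n$ for agents with different valuations, including monotone ones. This restriction is typical of topological arguments, and it is sometimes necessary: without assumptions on empty pieces, envy-free division of a segment is guaranteed exactly for prime powers (Avvakumov and Karasev, 2021).

Bounds on the money needed were first studied for general bundles by Halpern and Shah (2019). With marginal values bounded by one, a total subsidy of $n-1$ suffices for additive valuations (Brustle et al., 2020; Lu et al., 2026). For monotone goods the quadratic bound of Brustle et al.\ (2020) has been lowered to $O(n\log n)$ by Dupr\'e la Tour et al.\ (2026). The bound $O(n^{3/2}\sqrt{\log n})$ holds for nonnegative or nonpositive valuations (Dupr\'e la Tour and Suzuki, 2026), and for arbitrary valuations when $n$ is a prime power (Dupr\'e la Tour and Fujii, 2025). These bounds carry over to transfers among the agents, the model of Narayan et al.\ (2021).

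Here we prove that disregarding a constant number of items is enough for every $n$, and that the worst-case total transfer is $\Theta(n)$. As far as we know, neither fact had been established even for monotone valuations. The proofs use periodic motions of partitions in which the bundles cyclically trade places. Shifting time gives a symmetry of prime order whatever $n$ is.

Section \ref{sec:pre} fixes the notation. In Section \ref{sec:rot} we define rotating partitions and prove a matching theorem for them. Section \ref{sec:bal} derives the result on balanced allocations. In Section \ref{sec:pay} we combine the matching theorem with dual prices of the assignment problem to bound transfers and subsidies. Section \ref{sec:end} lists the questions that remain open.

\section{Preliminaries}\label{sec:pre}

An \emph{instance} has agents $1,\ldots,n$ with $n\ge2$, a nonempty set of items $M=\{1,\ldots,m\}$, and valuations $v_i:2^M\to\R$ with $v_i(\varnothing)=0$. An \emph{allocation} is a partition $(A_1,\ldots,A_n)$ of $M$, in which empty bundles are allowed. It is \emph{balanced} if the sizes of the bundles differ by at most one. It is $\mathrm{EF}[c,c]$ if for all $i,j$ there are $S\subseteq A_i$ and $S'\subseteq A_j$, of size at most $c$, with $v_i(A_i\setminus S)\ge v_i(A_j\setminus S')$. For nondecreasing valuations one may take $S=\varnothing$, which is the usual envy-freeness up to $c$ goods.

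A set function has \emph{bounded marginals} if adding one item changes its value by at most $1$ in absolute value. An allocation with payments $y\in\R^n$ is \emph{envy-free} if $v_i(A_i)+y_i\ge v_i(A_j)+y_j$ for all $i,j$. The payments are \emph{transfers} if $\sum_i y_i=0$, and \emph{subsidies} if $y\ge0$. The \emph{minimax share} of agent $i$ is the minimum of $\max_j v_i(A_j)$ over all allocations.

A set function $G$ is \emph{submodular} if $G(J\cup J')+G(J\cap J')\le G(J)+G(J')$ for all $J,J'$. We write $a^+=\max\{a,0\}$ and $\ii=\sqrt{-1}$.

Finally, we recall some standard topology (see Milnor and Stasheff, 1974, and tom Dieck, 1987). Let $q$ be an odd prime, and take cohomology with coefficients in $\mathbb{F}_q$.

\begin{itemize}
\item[(T1)] If a section of a complex vector bundle of rank $\nu$ over $Y$ has zero set $Y_0$, then the Euler class of the bundle lies in the image of $H^{2\nu}(Y,Y\setminus Y_0)\to H^{2\nu}(Y)$.
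\item[(T2)] Let $E_d$ be the join of $d+1$ copies of $\Z_q$, with the free diagonal action. The bundle over $E_{2\nu}/\Z_q$ associated with a sum of $\nu$ nontrivial complex characters of $\Z_q$ has nonzero Euler class.
\end{itemize}

For (T2), note that over $B\Z_q$ this class is a nonzero multiple of the $\nu$-th power of the polynomial generator of degree two. The map $H^{2\nu}(B\Z_q)\to H^{2\nu}(E_{2\nu}/\Z_q)$ is injective because $E_{2\nu}$ is $(2\nu-1)$-connected.

\section{Rotating partitions}\label{sec:rot}

Throughout this section we fix a number of bundles $N\ge2$ and a prime $q>\max\{N,16m\}$. We put $h=q/N$ and $\eta=1/(4N)$.

\begin{definition}
A \emph{rotating partition} is a right-continuous step function $X:\R\to2^M$ of period $q$ such that, for every $\theta$, the sets $X(\theta+jh)$, $j\in\Z_N$, form a partition of $M$. Its \emph{length} is the number of pairs $(g,\theta)\in M\times[0,q)$ such that item $g$ enters or leaves $X$ at time $\theta$.
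\end{definition}

\begin{example}
For $a\in\Z_q$, let $X^a(\theta)=M$ if $\theta\in[a,a+h)$ modulo $q$, and $X^a(\theta)=\varnothing$ otherwise. Every item contributes $2$ to the length of $X^a$. No item contributes less than that to any rotating partition, since $N\ge2$.
\end{example}

The distance between $X$ and $X'$ is $\int_0^q|X(\theta)\triangle X'(\theta)|\,d\theta$. A \emph{state} is a pair $z=(X,s)$ with $s\in[0,m]$. The number $s$ indicates that the first $s$ items are set aside. For $c\in\R$, the shift $\tau_c$ replaces $X$ by $X(\cdot+c)$ and keeps $s$. We use three kinds of continuous functions.

\begin{itemize}
\item An \emph{invariant} is a real function $\Delta$ of the state with $\Delta(\tau_1z)=\Delta(z)$.
\item A \emph{harmonic} is a complex function $\chi$ of the state with $\chi(\tau_1z)=\zeta\chi(z)$ for some fixed $q$-th root of unity $\zeta\ne1$.
\item A \emph{test function} is a real function $\phi(z,\theta)$ with $\phi(\tau_cz,\theta)=\phi(z,\theta+c)$ for all $c\in\R$.
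\end{itemize}

A test function $\phi$ has period $q$ in $\theta$, and its mean $\bar\phi(z)=\frac1q\sum_{t=0}^{q-1}\phi(z,t)$ is an invariant. We call $\phi$ \emph{level} at $z$ if $\phi(z,t)=\bar\phi(z)$ for all integers $t$. This is equivalent to the vanishing at $z$ of the $(q-1)/2$ harmonics
\[
\sum_{t=0}^{q-1}\phi(z,t)e^{-2\pi\ii kt/q},\qquad k=1,\ldots,(q-1)/2.
\]

\begin{definition}
A set $Z$ of states is \emph{crossing} if every invariant that is nonpositive on $Z\cap\{s=0\}$ and nonnegative on $Z\cap\{s=m\}$ has a zero in $Z$.
\end{definition}

The two signs can be exchanged by negating the invariant. Since $s$ itself is an invariant, a crossing set contains a state with $s=0$. The first lemma says that each equation we impose costs only a constant amount of length.

\begin{lemma}\label{lem:zero}
For every $\nu\ge1$ there is a compact set $K_\nu$ of states, all of length at most $2m+8\nu$, such that the common zeros in $K_\nu$ of any $\nu$ harmonics form a crossing set.
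\end{lemma}
\begin{proof}
Fix $a\in\Z_q$, and call the fractional part of $(\theta-a)/h$ the \emph{phase} of $\theta$. Given a rotating partition $X$ and $\lambda\in[0,1]$, define $H_a(X,\lambda)$ item by item. Item $g$ behaves as in $X^a$ at times of phase less than $m\lambda-g+1$, and as in $X$ at all other times. The phase has period $h$, so the result is a rotating partition. It depends continuously on $(X,\lambda)$, and
\[
H_a(X,0)=X,\qquad H_a(X,1)=X^a,\qquad \tau_1H_a(X,\lambda)=H_{a-1}(\tau_1X,\lambda).
\]

The length of $H_a(X,\lambda)$ exceeds that of $X$ by at most $4$. Indeed, at most one item $g$ has $0<m\lambda-g+1<1$, and no other item contributes more than it did to $X$. New changes of $g$ occur only at the phases $0$ and $m\lambda-g+1$. Among the $N$ times of a period with a given phase, $g$ is present just before exactly one and just after exactly one. So each of the two phases contributes at most $2$.

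Let the generator of $\Z_q$ act on each factor of $E_d$ by $a\mapsto a-1$. Put $\Phi_0(a)=X^a$, and on $E_d=E_{d-1}*\Z_q$ put
\[
\Phi_d\big((1-\lambda)\xi\oplus\lambda a\big)=H_a\big(\Phi_{d-1}(\xi),\lambda\big).
\]
By the identities above, $\Phi_d$ is well defined, continuous and equivariant. Its values have length at most $2m+4d$. We take $K_\nu=\Phi_{2\nu}(E_{2\nu})\times[0,m]$.

Any $\nu$ harmonics define a section of a bundle over $Y=(E_{2\nu}/\Z_q)\times[0,m]$. Its Euler class is nonzero by (T2). Suppose that some invariant $\Delta$ shows that their common zeros in $K_\nu$ are not crossing. The sign of $\Delta$ splits the zero set of the section into disjoint closed sets $Y_+$ and $Y_-$, where $Y_+$ misses $\{s=0\}$ and $Y_-$ misses $\{s=m\}$. By the Mayer--Vietoris sequence,
\[
H^{2\nu}\big(Y,Y\setminus(Y_+\cup Y_-)\big)\cong H^{2\nu}(Y,Y\setminus Y_+)\oplus H^{2\nu}(Y,Y\setminus Y_-).
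\]
Each set $Y\setminus Y_\pm$ contains a deformation retract of $Y$, so both summands map to zero in $H^{2\nu}(Y)$. This contradicts (T1).
\end{proof}

We now extract bundles from a state $z=(X,s)$. The \emph{presence} of item $g$ in a time interval $I$ is
\[
x_g(I)=\min\{1,(g-s)^+\}\int_I\mathbf 1[g\in X(\theta)]\,d\theta .
\]
A set $S\subseteq M$ is an \emph{option} at time $\theta$ if the product
\[
\prod_{g\in S}\big(x_g([\theta,\theta+4])-4+2\eta\big)^+\ \prod_{g\notin S}\big(4-\eta-x_g([\theta,\theta+4])\big)^+
\]
is positive. The items of presence greater than $4-3\eta/2$ always form an option. We may therefore divide the product by its sum over all $S$. This gives test functions $\omega_S(z,\theta)\ge0$ that add up to $1$ and are positive exactly for the options. For an integer $t$ let
\[
R_t=\{g:x_g([t,t+8])>8-\eta\},\qquad T_t=\{g:x_g([t,t+8])\ge\eta\}.
\]

\begin{lemma}\label{lem:opt}
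Fix a state and $a\in\R$. For $j=0,\ldots,N-1$ let $t_j=\lfloor a+jh\rfloor$, and let $B_j$ be the union of all options at times in $[a,a+3]+jh$.
\begin{itemize}
\item[(i)] For every integer $t$, every option $S$ at a time in $[t,t+4]$ satisfies $R_t\subseteq S\subseteq T_t$. In particular $B_j\subseteq T_{t_j}$.
\item[(ii)] The sets $B_j$ are pairwise disjoint.
\item[(iii)] The union of the sets $T_{t_j}$ contains every item $g\ge s+1$ and no item $g\le s$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\theta\in[t,t+4]$, then $[\theta,\theta+4]\subseteq[t,t+8]$. An item of $R_t$ has presence greater than $4-\eta$ in the smaller interval, so it belongs to $S$. An item of $S$ has presence greater than $4-2\eta$ there, so it belongs to $T_t$.

For the other two claims let $I=[a+3,a+4]$. By the partition property,
\begin{equation}\label{eq:sum}
\sum_{j=0}^{N-1}x_g(I+jh)=\min\{1,(g-s)^+\}.
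\end{equation}

(ii) We have $I\subseteq[\theta,\theta+4]$ for every $\theta\in[a,a+3]$. Hence $g\in B_j$ implies $x_g(I+jh)>1-2\eta>1/2$. By (\ref{eq:sum}) this holds for at most one $j$.

(iii) If $g\ge s+1$, some term of (\ref{eq:sum}) is at least $1/N$, and $I+jh\subseteq[t_j,t_j+8]$. If $g\le s$, its presence is always zero.
\end{proof}

Thus each of the $N$ bundles may pick its option at its own time, as long as these times are close. We want to use this freedom to serve every agent. A failure will be detected by the minimizers of submodular functions, through the following lemma.

\begin{lemma}\label{lem:chain}
Let $\mathcal G$ be a nonempty family of submodular functions on the subsets of a finite set, totally ordered by pointwise comparison. Suppose that $G(\varnothing)=0$ and $\min G<0$ for all $G\in\mathcal G$. Then some element belongs to every minimizer of every $G\in\mathcal G$.
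\end{lemma}
\begin{proof}
If the claim fails, choose for each element a function with a minimizer that avoids it. So it suffices to treat a finite family $G_1\ge\cdots\ge G_k$. Let $J_1$ be inclusion-minimal with $G_1(J_1)<0$. Given $J_l$, we have $G_{l+1}(J_l)<0$, so we can choose $J_{l+1}\subseteq J_l$ inclusion-minimal with $G_{l+1}(J_{l+1})<0$. The last set $J_k$ is nonempty.

Let $J$ minimize $G_l$. If $J_l\not\subseteq J$, then $G_l(J\cap J_l)\ge0$ by minimality. This gives the contradiction
\[
G_l(J\cup J_l)\le G_l(J)+G_l(J_l)-G_l(J\cap J_l)<G_l(J).
\]
Hence $J\supseteq J_l\supseteq J_k$.
\end{proof}

We can now state the matching theorem. One should read $w_i(z,\theta)>0$ as saying that agent $i$ accepts the bundle on display at time $\theta$. Part (b) is enforced by an additional equation, as in the constraint method of Blagojevi\'c et al.\ (2014). For prime powers, a similar even spread of the cuts appears in Joji\'c et al.\ (2021) and is used by Dupr\'e la Tour and Fujii (2025).

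\begin{theorem}\label{thm:match}
Let $r$ be a positive integer and $\kappa=32r+65$. Let $\mathcal H$ be a list of at most $rq/2$ harmonics, and let $w_1,\ldots,w_N$ be nonnegative test functions. Assume that, at every common zero $z$ of $\mathcal H$, none of the functions
\[
W_i(z,\theta)=\sum_{j\in\Z_N}w_i(z,\theta+jh)
\]
vanishes identically on a time interval of length $1$. Then there is a crossing set $Z$ such that for every $z\in Z$:
\begin{itemize}
\item[(a)] all harmonics of $\mathcal H$ vanish at $z$;
\item[(b)] $|T_t\setminus R_t|\le\kappa$ for all integers $t$;
\item[(c)] there are $a\in\R$, times $\theta_1,\ldots,\theta_N\in[a,a+3]$ and a bijection $\sigma:\{1,\ldots,N\}\to\Z_N$ with $w_i(z,\theta_i+\sigma(i)h)>0$ for all $i$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\nu=|\mathcal H|+q-1$. By compactness and periodicity there is $\Lambda>0$ such that $\Lambda\int_a^{a+1}W_i(z,\theta)\,d\theta\ge1$ for all $i$, all $a$ and all common zeros $z\in K_\nu$ of $\mathcal H$. For any state $z$, any $a<b$ and $J\subseteq\Z_N$ put
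\[
G_{a,b}(J)=\sum_{i=1}^N\min\Big\{1,\ \Lambda\sum_{j\in J}\int_a^bw_i(z,\theta+jh)\,d\theta\Big\}-|J|.
\]
This function is submodular, vanishes at $\varnothing$, and does not decrease when $[a,b]$ grows. Moreover,
\begin{equation}\label{eq:shift}
G_{a+jh,\,b+jh}(J)=G_{a,b}(J+j).
\end{equation}
Consider the test functions
\begin{align*}
\mu(z,a)&=\min_{b\in[a+1,a+3]}\Big(\min_{J\not\ni0}G_{a,b}(J)-\min_JG_{a,b}(J)\Big),\\
\mu^*(z,\theta)&=\max_{a\in[\theta,\theta+1]}\mu(z,a),\\
\phi(z,\theta)&=\sum_{g\in M}\min\Big\{1,\ \frac{x_g([\theta,\theta+8])}{\eta},\ \frac{8-x_g([\theta,\theta+8])}{\eta}\Big\}.
\end{align*}
Observe that $\mu(z,a)>0$ if and only if $0$ lies in every minimizer of $G_{a,b}$ for every $b\in[a+1,a+3]$.

Let $Z$ be the set of common zeros of $\mathcal H$ in $K_\nu$ at which $\phi$ and $\mu^*$ are level. It is defined by $\nu$ harmonics, so it is crossing by Lemma \ref{lem:zero}. Fix $z\in Z$. Property (a) holds by definition.

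For (b), note that $|T_t\setminus R_t|\le\phi(z,t)$. An item $g\ge s+1$ contributes to $\phi(z,t)$ only if it enters or leaves $X$ during $(t,t+8)$, and each time lies in at most eight such intervals. The items $g\le s$ contribute nothing, and there is at most one other item. Since $\phi$ is level and $8\nu\le(4r+8)q$,
\[
|T_t\setminus R_t|\le\bar\phi(z)\le\frac{8(2m+8\nu)}{q}+1<32r+66.
\]
The left side is an integer, so (b) follows.

Suppose that (c) fails, and let $1\le b-a\le3$. Join $i$ to $j\in\Z_N$ whenever $\int_a^bw_i(z,\theta+jh)\,d\theta>0$. This bipartite graph has no perfect matching. By Hall's theorem some $J\subseteq\Z_N$ has fewer than $|J|$ neighbors, so $\min G_{a,b}<0$. Also $G_{a,b}(\Z_N)=0$, by the choice of $\Lambda$. We now apply Lemma \ref{lem:chain} twice.

First take the functions $G_{0,b}$ with $b\in[1,3]$. Some $j$ lies in all their minimizers, so $\mu(z,jh)>0$ by (\ref{eq:shift}). Hence $\mu^*(z,\lfloor jh\rfloor)>0$. As $\mu^*$ is level, every interval $[t,t+1]$ with $t\in\Z$ contains a point $a$ with $\mu(z,a)>0$.

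Next take the submodular functions $J\mapsto G_{a,0}(\Z_N\setminus J)$ with $a\in[-3,-1]$. We find an element $k$ that lies in no minimizer of any of these $G_{a,0}$. Put $b=kh$. By (\ref{eq:shift}), $0$ lies in no minimizer of $G_{a,b}$ for any $a\in[b-3,b-1]$.

The interval $[b-3,b-1]$ contains some $[t,t+1]$ with $t\in\Z$, and hence a point $a$ with $\mu(z,a)>0$. Since $b\in[a+1,a+3]$, the element $0$ lies in every minimizer of $G_{a,b}$. This is a contradiction.
\end{proof}

\section{Balanced allocations}\label{sec:bal}

In this section the valuations are arbitrary, and their marginals need not be bounded. A small instance shows why items must be removed from both bundles in a comparison.

\begin{example}
Two agents have the same additive valuation over two items, worth $1$ and $-1$. In a balanced allocation one agent gets value $-1$ and the other gets value $1$. Removing just one of the two items does not eliminate the envy.
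\end{example}

The next theorem is our main result.

\begin{theorem}\label{thm:ef}
Every instance has a balanced allocation $(A_1,\ldots,A_n)$ that is $\mathrm{EF}[195,195]$. More precisely, for every agent $i$ there are sets $S^i_j\subseteq A_j$, $j=1,\ldots,n$, with $|A_j\setminus S^i_j|\le195$ and $v_i(S^i_i)\ge v_i(S^i_j)$ for all $j$.
\end{theorem}
\begin{proof}
Let $k=\lfloor m/n\rfloor$ and $\kappa=97$. If $k\le\kappa$, take any balanced allocation and $S^i_j=\varnothing$. So assume that $k>\kappa$, and let $N=n$. Define
\[
w_i(z,\theta)=\sum_{(S_0,\ldots,S_{N-1})}\ \prod_{j=0}^{N-1}\omega_{S_j}(z,\theta+jh),
\]
where the sum runs over the tuples of sets with $v_i(S_0)\ge v_i(S_j)$ for all $j$. If we choose one option at each of the times $\theta+jh$, agent $i$ has a favorite among them. Hence $W_i$ is positive everywhere.

Let $F(z,\theta)=\sum_S\omega_S(z,\theta)|S|$, and let $\mathcal H$ consist of the harmonics that make $F$ level. Theorem \ref{thm:match} applies with $r=1$ and gives a crossing set $Z$. For $z\in Z$ and any integer $t$, Lemma \ref{lem:opt}(i) yields $|R_t|\le\bar F(z)\le|T_t|$. Together with (b), this gives
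\begin{equation}\label{eq:size}
\bar F(z)-\kappa\le|R_t|\le|T_t|\le\bar F(z)+\kappa.
\end{equation}
If $s=0$, then $n$ of the sets $T_t$ cover $M$, so $\bar F(z)\ge k-\kappa$. If $s=m$, the only option is $\varnothing$, so $\bar F(z)=0<k-\kappa$. Since $Z$ is crossing, we can fix $z\in Z$ with $\bar F(z)=k-\kappa$.

Take $a$, $\theta_i$ and $\sigma$ from (c), and the disjoint sets $B_j$ from Lemma \ref{lem:opt}. By (\ref{eq:size}), each $B_j$ has at most $k$ items and every option has at least $k-2\kappa$ items. Give $B_{\sigma(i)}$ to agent $i$, and distribute the remaining items so that every bundle has $k$ or $k+1$ items.

Fix $i$. Since $w_i(z,\theta_i+\sigma(i)h)>0$, there are options $S^i_j$ at the times $\theta_i+\sigma(j)h$, $j=1,\ldots,n$, among which $S^i_i$ is a favorite of $i$. Finally, $S^i_j\subseteq B_{\sigma(j)}\subseteq A_j$ and $|A_j\setminus S^i_j|\le2\kappa+1=195$.
\end{proof}

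In particular, any number of agents with nondecreasing valuations have a balanced allocation that is envy-free up to $195$ goods. For nonincreasing valuations it suffices to remove items from the bundle of the envious agent.

\section{Envy-free payments}\label{sec:pay}

From now on all valuations have bounded marginals, and $\kappa=193$. Theorem \ref{thm:ef} does not by itself give small payments, because small amounts of envy can add up along long chains of agents. We shall instead make the total envy bounded, and collect all rounding errors in one bundle.

The first lemma converts such a situation into exact envy-freeness. Its payments are a dual solution of the assignment problem (Shapley and Shubik, 1972), obtained by the longest-path formula of Halpern and Shah (2019).

\begin{lemma}\label{lem:dual}
Let $(A_1,\ldots,A_n)$ be a partition of $M$ and let $u\in\R^n$. Put
\[
p(S)=\min_{1\le i\le n}\big(u_i-v_i(S)\big),\qquad d(i,j)=u_i-v_i(A_j)-p(A_j).
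\]
Suppose that $d(j,j)\le1/(n-1)$ and $d(n,j)\le C$ for all $j<n$. Then the bundles can be assigned to the agents in an envy-free way, with the holder of $A_j$ receiving a payment in $[p(A_j),\,p(A_j)+C+1]$.
\end{lemma}
\begin{proof}
All $d(i,j)$ are nonnegative, and $d(l,n)=0$ for some agent $l$. Give $A_n$ to $l$, give $A_l$ to agent $n$ if $l\ne n$, and give $A_j$ to $j$ otherwise. The sum of $d$ over this assignment is at most $C+1$.

Now choose an assignment that minimizes this sum, and let $i_j$ be the holder of $A_j$. Give the arc $(j,k)$ the weight $d(i_j,j)-d(i_j,k)$. By minimality no cycle has positive weight. Let $\rho_j$ be the largest weight of a simple path starting at $j$, the empty path included. Then
\[
0\le\rho_j\le\sum_kd(i_k,k)\le C+1,\qquad \rho_j\ge d(i_j,j)-d(i_j,k)+\rho_k .
\]
The last inequality says that the payments $p(A_j)+\rho_j$ are envy-free.
\end{proof}

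Nothing is assumed about $A_n$. What matters is that one agent is nearly indifferent among the other bundles. To produce such bundles from Theorem \ref{thm:match}, we need a classical fact about functions with a spectral gap. We include its proof, which uses the Fej\'er--Korovkin kernel.

\begin{lemma}\label{lem:gap}
Let $W\ge0$ be continuous, of period $h>1$, and not identically zero. Suppose that $\int_0^hW(\theta)e^{-2\pi\ii k\theta/h}\,d\theta=0$ for $k=1,\ldots,\lfloor h\rfloor$. Then $W$ does not vanish identically on any interval of length $1$.
\end{lemma}
\begin{proof}
After a translation, suppose that $W=0$ on $[-1/2,1/2]$. Let $L=\lfloor h\rfloor$, $\alpha=\pi/(L+1)$ and $c_k=\sin(k\alpha)$. The trigonometric polynomial
\[
Q(\xi)=(\cos\xi-\cos\alpha)\Big|\sum_{k=1}^Lc_ke^{\ii k\xi}\Big|^2
\]
has degree at most $L$. Its constant term is zero, because $c_0=c_{L+1}=0$ and $c_{k-1}+c_{k+1}=2c_k\cos\alpha$. Hence $\int_{-h/2}^{h/2}W(\theta)Q(2\pi\theta/h)\,d\theta=0$. Since $\pi/h>\alpha$, the factor $Q(2\pi\theta/h)$ is negative for $1/2\le|\theta|\le h/2$, except at finitely many points. So $W$ vanishes there too, a contradiction.
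\end{proof}

\begin{proposition}\label{prop:price}
Let $N\ge2$, and let $v_1,\ldots,v_N$ and $f$ be set functions with bounded marginals. There are invariants $u_1,\ldots,u_N,\bar F$ and a crossing set $Z$ with the following property. For $z=(X,s)\in Z$ write $p(S)=\min_{i\le N}(u_i(z)-v_i(S))$. Then there are disjoint sets $A_1,\ldots,A_N$ such that
\begin{itemize}
\item[(i)] $u_i(z)-v_i(A_i)\le p(A_i)+1/N$ for all $i$;
\item[(ii)] $|p(A_i)|\le\kappa$ and $|f(A_i)-\bar F(z)|\le\kappa$ for all $i$;
\item[(iii)] the set $U=M\setminus\bigcup_iA_i$ contains all items $g\le s$ and at most $\kappa N$ of the items $g\ge s+1$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $\beta>N\ln N$. For every state put
\begin{align*}
u_i'(z)&=\frac1\beta\ln\int_0^q\sum_S\omega_S(z,\theta)e^{\beta v_i(S)}\,d\theta,\\
p'(z,S)&=\min_{i\le N}\big(u_i'(z)-v_i(S)\big),\\
w_i(z,\theta)&=\sum_S\omega_S(z,\theta)\Big(\frac1N+p'(z,S)+v_i(S)-u_i'(z)\Big)^+.
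\end{align*}
The functions $u_i'$ are continuous and unchanged by all shifts, so the $w_i$ are test functions.

No $w_i(z,\cdot)$ is identically zero. Otherwise every option $S$ would satisfy
\[
e^{\beta(v_i(S)-u_i'(z))}\le e^{-\beta/N}\sum_{l=1}^Ne^{\beta(v_l(S)-u_l'(z))}.
\]
Multiplying by $\omega_S(z,\theta)$, summing over $S$ and integrating over $[0,q]$ would give $1\le Ne^{-\beta/N}<1$.

Consider the test functions $P=\sum_S\omega_S\,p'(z,S)$ and $F=\sum_S\omega_S\,f(S)$. Let $\mathcal H$ consist of the $q-1$ harmonics that make $P$ and $F$ level, together with
\[
\int_0^hW_i(z,\theta)e^{-2\pi\ii k\theta/h}\,d\theta,\qquad 1\le i\le N,\quad1\le k\le\lfloor h\rfloor.
\]
The shift $\tau_1$ multiplies this integral by $e^{2\pi\ii kN/q}$. Since $N$ does not divide $q$, we have $0<kN<q$, so the integral is a harmonic. In all, $|\mathcal H|\le2q$. By Lemma \ref{lem:gap} the assumption of Theorem \ref{thm:match} holds. With $r=4$ we obtain a crossing set $Z$ and $\kappa=193$. Put $u_i=u_i'-\bar P$, so that $p(S)=p'(z,S)-\bar P(z)$.

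Let $z\in Z$. By (c), for each $i$ there is an option $A_i$ at time $\theta_i+\sigma(i)h$ that satisfies (i). These sets are disjoint by Lemma \ref{lem:opt}(ii).

Let $t=t_{\sigma(i)}$. The set $A_i$ and all options at time $t$ lie between $R_t$ and $T_t$, so they differ in at most $\kappa$ items. Both $p'(z,\cdot)$ and $f$ have bounded marginals, while $P(z,t)=\bar P(z)$ and $F(z,t)=\bar F(z)$. This proves (ii).

By Lemma \ref{lem:opt}(iii), no item $g\le s$ is used, and every item $g\ge s+1$ of $U$ lies in one of the $N$ sets $T_{t_j}\setminus R_{t_j}$. This proves (iii).
\end{proof}

The following theorem shows that a single agent can bear everything beyond a constant payment.

\begin{theorem}\label{thm:transfer}
Every instance with bounded marginals has an envy-free allocation with payments in which $n-1$ agents receive amounts in $[0,1160]$, and the remaining agent receives an amount in $[-193n,\,193n+1160]$. Consequently, there is an envy-free allocation with transfers $y$ such that $\sum_i|y_i|\le2706\,n$.
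\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:price} with $N=n$ and $f=v_n$, at a state of $Z$ with $s=0$. Then $|U|\le\kappa n$. For $j<n$, properties (i) and (ii) give
\[
u_n-v_n(A_j)-p(A_j)\le u_n-v_n(A_n)+3\kappa\le4\kappa+1.
\]
So Lemma \ref{lem:dual} applies to $(A_1,\ldots,A_{n-1},A_n\cup U)$ with $C=4\kappa+1$. We have $|p(A_j)|\le\kappa$ for $j<n$, and $|p(A_n\cup U)|\le\kappa+\kappa n$. Adding $\kappa$ to every payment gives the stated ranges, since $6\kappa+2=1160$.

The absolute values of these payments add up to at most $1353n$. Subtracting their mean preserves envy-freeness and at most doubles this sum.
\end{proof}

To obtain subsidies, the exceptional payment must not be very negative. We control it through the number $s$ of items set aside.

\begin{theorem}\label{thm:subsidy}
Consider an instance with bounded marginals in which either
\begin{itemize}
\item[(1)] $v_i(S)\le0$ for all $i$ and $S$, or
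\item[(2)] every agent has a minimax share of at least $400n$.
\end{itemize}
Then there is an envy-free allocation with subsidies of total at most $1546\,n$.
\end{theorem}
\begin{proof}
For $n=2$, subtract the smaller payment from both payments in Theorem \ref{thm:transfer}. So let $n\ge3$. Apply Proposition \ref{prop:price} with $N=n-1$ and $f=v_n$, and put $u_n=\bar F+2\kappa$.

At every $z\in Z$ and for all $j<n$ we have $p(A_j)\le\kappa\le u_n-v_n(A_j)\le3\kappa$. Therefore including agent $n$ in the minimum that defines $p$ does not change $p(A_j)$, and we do so from now on. Lemma \ref{lem:dual} applies to $(A_1,\ldots,A_{n-1},U)$ with $C=4\kappa+1$.

Let $\hat v_i$ be the piecewise linear function on $[0,m]$ with $\hat v_i(g)=v_i(\{1,\ldots,g\})$ at the integers. Consider the invariant
\[
\Delta(z)=\min_{1\le i\le n}\big(u_i(z)-\hat v_i(s)\big)-\kappa n.
\]
By (iii), $|v_i(U)-\hat v_i(s)|\le\kappa N+2\le\kappa n$. If $\Delta(z)=0$ for some $z\in Z$, it follows that $0\le p(U)\le2\kappa n$. After adding $\kappa$, the payments of Lemma \ref{lem:dual} are then nonnegative, with total at most $(6\kappa+2)n+2\kappa n=1546n$.

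It remains to check the signs of $\Delta$ at the two ends of $Z$. At $s=0$ we have $\Delta=\min_iu_i-\kappa n$. At $s=m$ the sets $A_1,\ldots,A_{n-1}$ are empty, so (i) and (ii) give $-\kappa\le u_i\le3\kappa$ for all $i\le n$.

(1) Let $\gamma=\min_i|v_i(M)|$. If $\gamma\le\kappa(n+1)$, give all the items and a subsidy of $\gamma$ to an agent attaining this minimum. This is envy-free, and we are done. Otherwise, at $s=m$ we get $\Delta\ge\gamma-\kappa-\kappa n>0$. At $s=0$ we have $u_1\le v_1(A_1)+\kappa+1\le\kappa+1$, so $\Delta<0$.

(2) At $s=0$ we have $v_i(U)\le\kappa N<400n$. So for each agent $i$ some $j<n$ has $v_i(A_j)\ge400n$. Hence $u_i\ge v_i(A_j)+p(A_j)\ge400n-\kappa$, and $\Delta>0$. The allocation $(M,\varnothing,\ldots,\varnothing)$ shows that $v_i(M)\ge400n$, so $\Delta<0$ at $s=m$.
\end{proof}

Case (1) contains all monotone chores. Case (2) contains all subadditive valuations with $v_i(M)\ge400n^2$ for every $i$. The last example shows that the linear order cannot be improved in Theorem \ref{thm:transfer} or in case (1).

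\begin{example}
Let $v_i(S)=|S|$ for all $i$, and $m=\lfloor n/2\rfloor$. Envy-free transfers must be $y_i=m/n-|A_i|$, and at least $n-m$ bundles are empty. Thus
\[
\sum_i|y_i|\ge\frac{2m(n-m)}{n}\ge\frac{n^2-1}{2n}.
\]
Now let $v_i(S)=-|S|$ and $m=n-1$. Some bundle is empty, so envy-free subsidies satisfy $y_i\ge|A_i|$. Their total is at least $n-1$.
\end{example}

\section{Concluding Remarks}\label{sec:end}

We have shown that balanced allocations that are envy-free up to a constant number of items exist for all valuations and all numbers of agents. We have also determined the order of the money needed in two settings: it is $\Theta(n)$ for transfers under arbitrary valuations, and for subsidies under nonpositive valuations.

Two related questions are not settled here. Our constant is $195$, and we have not tried to optimize it, whereas the constant $1$ is known for prime powers. For monotone goods with small minimax shares, our linear bound holds for transfers only.

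This suggests the following problems: (1) to decide whether balanced $\mathrm{EF}[1,1]$ allocations exist for every $n$, (2) to decide whether a linear total subsidy suffices for all monotone goods, (3) to dispense with the exceptional agent in Theorem \ref{thm:transfer}, and (4) to find such allocations in polynomial time.

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Avvakumov, S., Karasev, R., 2021. Envy-free division using mapping degree. Mathematika 67, 36--53.
\item \emph{Balanced Fair Division}, 2026. Preprint, arXiv:2612.29275.
\item B\'erczi, K., B\'erczi-Kov\'acs, E.R., Boros, E., Gedefa, F.T., Kamiyama, N., Kavitha, T., Kobayashi, Y., Makino, K., 2024. Envy-free relaxations for goods, chores, and mixed items. Theoret. Comput. Sci. 1002.
\item Biswas, A., Barman, S., 2018. Fair division under cardinality constraints. Proc. IJCAI, 91--97.
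\item Blagojevi\'c, P.V.M., Frick, F., Ziegler, G.M., 2014. Tverberg plus constraints. Bull. London Math. Soc. 46, 953--967.
\item Brustle, J., Dippel, J., Narayan, V.V., Suzuki, M., Vetta, A., 2020. One dollar each eliminates envy. Proc. ACM EC, 23--39.
\item Budish, E., 2011. The combinatorial assignment problem: approximate competitive equilibrium from equal incomes. J. Polit. Econ. 119, 1061--1103.
\item tom Dieck, T., 1987. Transformation Groups. De Gruyter, Berlin.
\item Dupr\'e la Tour, M., Fujii, K., 2025. Discrepancy and fair division for non-additive valuations. arXiv:2509.16802.
\item Dupr\'e la Tour, M., Mackenzie, S., Suzuki, M., 2026. Logarithmic subsidies suffice for envy-freeness with monotone valuations. arXiv:2612.40813.
\item Dupr\'e la Tour, M., Suzuki, M., 2026. Subquadratic subsidies for nonnegative or nonpositive valuations. arXiv:2609.08272.
\item Halpern, D., Shah, N., 2019. Fair division with subsidy. Proc. SAGT, 374--389.
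\item Joji\'c, D., Panina, G., \v{Z}ivaljevi\'c, R., 2021. Splitting necklaces, with constraints. SIAM J. Discrete Math. 35, 1268--1286.
\item Kyropoulou, M., Suksompong, W., Voudouris, A.A., 2020. Almost envy-freeness in group resource allocation. Theoret. Comput. Sci. 841, 110--123.
\item Lipton, R.J., Markakis, E., Mossel, E., Saberi, A., 2004. On approximately fair allocations of indivisible goods. Proc. ACM EC, 125--131.
\item Lu, X., Mackenzie, S., Suzuki, M., 2026. Optimal subsidy bounds for goods and chores: one dollar each suffices. arXiv:2607.10089.
\item Milnor, J.W., Stasheff, J.D., 1974. Characteristic Classes. Princeton University Press.
\item Narayan, V.V., Suzuki, M., Vetta, A., 2021. Two birds with one stone: fairness and welfare via transfers. arXiv:2106.00841.
\item Shapley, L.S., Shubik, M., 1972. The assignment game I: the core. Int. J. Game Theory 1, 111--130.
\item Suksompong, W., 2021. Constraints in fair division. ACM SIGecom Exchanges 19(2), 46--61.
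\end{list}

\end{document}
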